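\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The depth of nonabelian jump loci]
{The depth of nonabelian cohomology jump loci of K\"ahler manifolds}
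\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the depth of the degree one characteristic varieties of a compact K\"ahler manifold, in every rank and at representations that need not be unitary. If an irreducible local system of rank $\ell$ has Shafarevich dimension at least $k$, then its first Betti number is at most $\ell(1+c)^{1/k}$ times a constant depending only on $k$, where $c$ is the number of $k$--cells of the manifold. Both exponents are optimal. For $k=2$ we obtain a structure theorem: an irreducible representation of a K\"ahler group with $R\ge 3$ relators factors through an orbifold curve as soon as its first Betti number exceeds $\ell\sqrt{6R}$. We also obtain the Sarnak--Xue exponent $1/n$ for the first cohomology, with nontrivial irreducible coefficients, of arbitrary finite index subgroups of cocompact lattices in $\SU(n,1)$. The main tool is a quaternionic notion of positivity for products of twisted harmonic forms.
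\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}
\label{sec:intro}

On a compact K\"ahler manifold, the jumps of the first cohomology of rank one local systems are explained, up to finitely many exceptions, by maps to curves. In higher rank one knows a great deal about the germs of the jump loci, and much less about the geometric cause of a jump. We prove that, in every rank, a sufficiently large jump is caused by a fibration, and we determine the order of magnitude of the threshold.

\subsection{Characteristic varieties}
\label{ss:cv}

Throughout, $X$ is a compact connected K\"ahler manifold of dimension $n\ge 2$, with K\"ahler form $\omega$ and fundamental group $G$. For a representation $\rho\colon G\to \GL(V)$ on a complex vector space of dimension $\ell$, we write $b_1(X,\rho)$ for the dimension of $H^1(X,V)=H^1(G,V)$. Given a homomorphism of linear algebraic groups $\iota\colon \BB\to\GL(V)$, the degree one characteristic variety of {\em depth} $r$ is
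\[
\V^1_r(X,\iota)=\{\rho\in\Hom(G,\BB)\mid b_1(X,\iota\rho)\ge r\}\, .
\]

Dimca and Papadima \cite{DP} identified the germs of these varieties at the trivial representation with germs of resonance varieties, and Budur and Wang \cite{BW} treated arbitrary semisimple base points. The global picture is classical when $\ell=1$: the positive-dimensional components come from maps to curves, by work of Green and Lazarsfeld \cite{GL}, Beauville \cite{Be} and Arapura \cite{Ar}. When $\ell=2$ and $X$ is projective, Tran \cite{Tr} has recently described the components, starting from the classification of Corlette and Simpson \cite{CS}. Rank one twists of a fixed representation are studied by Liu and Suciu \cite{LS}. Our results hold uniformly for all $\ell$, and they apply to isolated points as well as to families.

\subsection{Shafarevich dimension}
\label{ss:sd}

Let $N$ be a normal subgroup of $G$. By a theorem of Campana \cite{Cam} and Koll\'ar \cite{Ko} (see \cite[\S 2.1]{CCE}), there is an almost holomorphic fibration $X\dashrightarrow Y_N$ with the following property. Let $Z$ be an irreducible normal compact complex space, mapped holomorphically to $X$ so as to pass through a very general point. Then the image of $Z$ lies in a fiber if and only if $\pi_1(Z)$ has finite image in $G/N$. We put $\sd(N)=\dim Y_N$.

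The {\em Shafarevich dimension} of $\rho$ is $\sd(\rho)=\sd(\ker\rho)$. It does not change when $X$ is replaced by a finite \'etale cover. For a subspace $W\subseteq H^1(G,V)$, consider the normal subgroup
\[
N_W=\{g\in\ker\rho\mid z(g)=0 \text{ for every cocycle $z$ with class in $W$}\}\, ,
\]
and put $\sd(W)=\sd(N_W)$. If $W'\subseteq W$, then $\sd(\rho)\le\sd(W')\le\sd(W)$. We denote by $H^1_{<k}(X,V)$ the sum of all subspaces $W$ with $\sd(W)<k$. This is the part of the cohomology that is accounted for by fibrations over bases of dimension less than $k$.

\subsection{The depth bound}
\label{ss:depth}

Let $c_k(X)$ be the least number of $k$--cells in a finite CW complex homotopy equivalent to $X$. Set
\[
\gamma_2=6,\qquad \gamma_k=2^{k(k-1)/2}\,\frac{(2k)!}{k!}\quad (k\ge 3),\qquad
\kappa_k(X)=\max\bigl\{2k,\ (\gamma_k\, c_k(X))^{1/k}\bigr\}\, .
\]

\begin{thm}
\label{thm:depth}
Let $\rho\colon G\to\GL(V)$ be irreducible of rank $\ell$, and let $2\le k\le n$. Then $H^1_{<k}(X,V)$ has codimension at most $\kappa_k(X)\,\ell$ in $H^1(X,V)$. In particular,
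\[
b_1(X,\rho)\le \kappa_k(X)\,\ell \qquad\text{whenever } \sd(\rho)\ge k\, .
\]
Consequently, for any $\iota\colon\BB\to\GL(V)$ and any $r>\kappa_k(X)\,\ell$, the local system attached to a point of $\V^1_r(X,\iota)$ has a composition factor of Shafarevich dimension less than $k$.
\end{thm}

The effect of the $k$--th root is easiest to see on finite covers, where counting cells gives only a bound that is linear in the degree.

\begin{corollary}
\label{cor:covers}
The following hold.
\begin{enumerate}
\item \label{cv1}
Suppose that $\sd(\rho)=k\ge 2$ and that $\rho$ is irreducible on every finite index subgroup of $G$. Then $b_1(X',\rho)\le \kappa_k(X)\,\ell\, d^{1/k}$ for every connected \'etale cover $X'\to X$ of degree $d$.
\item \label{cv2}
Let $\Gamma$ be a cocompact lattice in $\SU(n,1)$, $n\ge 2$. There is a constant $C$ such that
\[
\dim H^1(\Gamma',V)\le C\,\dim V\cdot[\Gamma:\Gamma']^{1/n}
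\]
for every finite index subgroup $\Gamma'$ and every nontrivial irreducible finite-dimensional complex representation $V$ of $\SU(n,1)$.
\end{enumerate}
\end{corollary}

The exponent $1/n$ is the one predicted in degree one, for congruence subgroups, by the conjecture of Sarnak and Xue \cite{SX}. For certain congruence towers better exponents are known, through the endoscopic classification \cite{MS}. The estimates of Di Cerbo and Stern \cite{DS} need no arithmetic, but depend on the injectivity radius. Corollary \ref{cor:covers} assumes nothing about arithmeticity, normality of $\Gamma'$, or the injectivity radius.

\subsection{Pencils}
\label{ss:pencils}

By a {\em pencil} we mean a surjective holomorphic map with connected fibers, $f\colon X\to Y$, onto a smooth curve. The fundamental group of a general fiber has normal image $N_f$ in $G$, and $\Gamma_f=G/N_f$ is the fundamental group of the orbifold structure on $Y$ defined by the multiple fibers; see \cite{CKO}. The pencil is {\em hyperbolic} if this orbifold is. When $\rho$ factors through $\Gamma_f$, we regard $H^1(\Gamma_f,V)$ as a subspace of $H^1(X,V)$. For $k=2$, Theorem \ref{thm:depth} has a sharper and purely group-theoretic form.

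\begin{thm}
\label{thm:pencil}
Suppose that $G$ has a finite presentation with $R\ge 3$ relators. Let $\rho$ be an irreducible representation of rank $\ell$ such that
\[
b_1(X,\rho)>\ell\sqrt{6R}\, .
\]
Then $\rho$ factors through $\Gamma_f$ for a hyperbolic pencil $f$, and
\[
0\le b_1(X,\rho)-\dim H^1(\Gamma_f,V)\le \tfrac12\bigl(\ell\sqrt{6R}+1\bigr)\, .
\]
\end{thm}

If $Y$ has genus $g$ and $\rho$ is nontrivial, then $\dim H^1(\Gamma_f,V)$ equals $(2g-2)\ell+\sum_p \rank(\rho(t_p)-1)$, where $t_p$ is a small loop around the orbifold point $p$. So Theorem \ref{thm:pencil} computes the first Betti number of every irreducible local system on $X$, with an error of at most $\ell\sqrt{6R}$.

\begin{corollary}
\label{cor:nonfib}
Suppose that $X$ has no hyperbolic pencil, and let $R$ be as above. Then $\V^1_r(X,\iota)$ is empty, for every $\iota\colon\BB\to\GL(V)$ and every $r>\ell\sqrt{6R}$. If moreover $X$ is a surface with Euler number $e$, the same holds for $r>\ell\,(12+\sqrt{6|e|})$.
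\end{corollary}

\subsection{Cup products}
\label{ss:cup}

Both theorems come from a nonabelian inequality of Castelnuovo--de Franchis type.

\begin{thm}
\label{thm:cup}
Let $\rho$ be irreducible of rank $\ell$, let $2\le k\le n$, and let $H\subseteq H^1(X,V)$ be a subspace of dimension $b>2k\ell$. Then at least one of the following holds.
\begin{enumerate}
\item \label{cp1}
The cup product $H^{\otimes k}\to H^k(X,V^{\otimes k})$ has rank at least $b^k/\gamma_k$.
\item \label{cp2}
For some $1\le j<k$, there is a subspace $W\subseteq H$ with $\sd(W)\le j$ and $\dim W\ge j\,(b/k-2\ell)>0$.
\end{enumerate}
If $k=2$ and \eqref{cp1} fails, then $\rho$ factors through $\Gamma_f$ for a hyperbolic pencil $f$, and $H\cap H^1(\Gamma_f,V)$ has dimension at least $b/2$.
\end{thm}

The closest earlier results concern trivial coefficients. They include the generalized Castelnuovo--de Franchis theorem of Catanese \cite{Cat}, the inequalities of Amor\'os \cite{Am} and of Lazarsfeld and Popa \cite{LP}, and the theorems of Gromov \cite{Gr1} and of Green and Lazarsfeld \cite{GL} on K\"ahler groups with few relators. In a fixed dimension, the lower bounds found there grow linearly with $b$. For a general non-unitary $\rho$, the space $H^1(X,V)$ is not spanned by holomorphic and antiholomorphic forms, so the usual starting point of such arguments is missing.

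\subsection{Optimality and scope}
\label{ss:opt}

Neither the linear dependence on $\ell$ nor the exponent $1/k$ can be improved.

\begin{thm}
\label{thm:sharp}
For each $k\ge 2$ there are a constant $C$ and smooth projective $k$--folds $X_d$ $(d\ge 1)$ with $c_k(X_d)\le Cd^k$, having the following property. For every positive multiple $\ell$ of $k$, there is an irreducible representation $\rho$ of $\pi_1(X_d)$ of rank $\ell$, with $\sd(\rho)=k$ and $b_1(X_d,\rho)\ge 2d\ell/k$.
\end{thm}

For $k=2$ these groups have presentations with at most $Cd^2$ relators, and the representations factor through no pencil. Hence the threshold in Theorem \ref{thm:pencil} is optimal up to an absolute constant. We do not claim that the constants $\gamma_k$ are best possible. Our results concern degree one and compact manifolds; we leave open the corresponding questions in higher degree and for quasi-projective manifolds.

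\section{A guide to the proofs}
\label{sec:guide}

A pluriharmonic metric attaches to two twisted harmonic $1$--forms a closed scalar $2$--form $\Phi(\alpha,\beta)$. In general $\Phi(\alpha,\alpha)$ is neither real nor of type $(1,1)$. It is, however, positive for a quaternionic structure on the complexified cotangent bundle, namely the one behind the twistor approach to Hodge theory \cite{Si2}. In Section \ref{sec:quat} we show that closed forms which are positive in this sense satisfy the Hodge index theorem. The pointwise input is G\aa rding's theory \cite{Ga}; compare Alesker's quaternionic Alexandrov inequality \cite{Al}. The passage to integrals follows Gromov \cite{Gr2}. As in Hu and Xiao \cite{HX}, this yields a reverse Khovanskii--Teissier inequality. Section \ref{sec:harm} constructs $\Phi$ and divides the subspaces $H\subseteq H^1(X,V)$ into stable and unstable ones.

The stable case is treated in Section \ref{sec:stable}. The $k$--th power of $\Phi$ defines a Hermitian matrix $S$ on $H^{\otimes k}$ that factors through the cup product. We choose a basis of $H$ by a minimization in the style of Kempf and Ness \cite{KN} and Barthe \cite{Ba}, and then use the inequality $(\tr S)^2\le \rank S\cdot\tr S^2$. The combination of these two steps is borrowed from the rank bounds for design matrices in \cite{DSW}. To estimate $\tr S^2$, we evaluate one factor $S$ at a point of $X$ and the other in cohomology. The pointwise factor is a sum of boundedly many terms of bounded trace norm, whatever the value of $\ell$. This is why $\gamma_k$ does not depend on the rank.

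An unstable $H$ contains many forms whose components span a small subbundle of the cotangent bundle. In Section \ref{sec:unst} we show that the zero sets of these forms cover an open subset of $X$ by compact complex subvarieties of small codimension, on which the representation becomes trivial. The results of the Introduction are deduced in Section \ref{sec:pfs}.

\section{Quaternionic positivity}
\label{sec:quat}

We write $\ii=\sqrt{-1}$, and we omit the wedge sign between forms of even degree.

\subsection{Linear algebra}
\label{ss:lin}

Let $T=T^{1,0}\oplus T^{0,1}$ be the space of complex-valued real-linear forms on an $n$--dimensional Hermitian vector space with fundamental form $\omega$. Define an antilinear algebra automorphism $\tau$ of $\bigwedge^\bullet T$ by
\[
\tau\eta=(-1)^q\,\bar\eta \qquad\text{for $\eta$ of type $(p,q)$}\, .
\]
It commutes with restriction to complex subspaces. On $T$ we have $\tau^2=-1$, so $T$ is a vector space of dimension $n$ over the quaternions $\HH$. Its $\HH$--subspaces are the $\tau$--stable complex subspaces. Put
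\[
\Lambda=\{\eta\in\textstyle\bigwedge^2T\mid \tau\eta=-\eta\}\, ,\qquad [\xi]=\ii\,\xi\wedge\tau\xi\in\Lambda\quad(\xi\in T)\, .
\]
The real vector space $\Lambda$ is a real form of $\bigwedge^2T$. Its elements have real $(1,1)$--part, while the sum of their two other parts is purely imaginary. We call a form {\em positive} if it is a sum $\sum[\xi_a]$, and {\em definite} if moreover the $\xi_a$ span $T$ over $\HH$. For instance $\omega=\sum[dz_a]$ is definite.

The dual of $T$ inherits an operator $\tau$, defined by $(\tau\xi)(\tau v)=\overline{\xi(v)}$. The assignment $\eta\mapsto -\ii\,\eta(v,\tau v)$ identifies $\Lambda$ with the space of quaternionic Hermitian forms on this dual, and sends $[\xi]$ to $|\xi(v)|^2+|(\tau\xi)(v)|^2$. By the quaternionic spectral theorem, if $\lambda$ is definite and $\zeta\in\Lambda$, there are an $\HH$--basis $\xi_1,\dots,\xi_n$ and real numbers $c_a$ with
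\begin{equation}
\label{eq:diag}
\lambda=\sum[\xi_a]\, ,\qquad \zeta=\sum c_a[\xi_a]\, .
\end{equation}

\begin{lemma}
\label{lem:point}
A product of $n$ elements of $\Lambda$ is real. Moreover:
\begin{enumerate}
\item \label{pt1}
A product of $n$ positive forms is nonnegative. The form $[\xi_1]\cdots[\xi_j]\,\omega^{n-j}$ is nonzero if and only if $\xi_1,\dots,\xi_j$ are independent over $\HH$.
\item \label{pt2}
Let $\lambda$ be definite, and let $\Theta$ be a product of $n-2$ definite forms. Then $[\xi]\lambda\Theta>0$ for $\xi\ne 0$. If $\zeta\in\Lambda$ and $\zeta\lambda\Theta=0$, then $\zeta^2\Theta\le 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In top degree, $\tau$ is $(-1)^n$ times conjugation. This gives the reality. The product $[\xi_1]\cdots[\xi_n]$ is nonzero exactly when the $\xi_a$ form an $\HH$--basis. It is then positive, because $\GL_n(\HH)$ is connected and the product is positive for $\xi_a=dz_a$. Part \eqref{pt1} and the first claim of \eqref{pt2} follow by expanding products and completing independent families to bases.

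By \eqref{eq:diag}, the polynomial $\zeta\mapsto\zeta^n/\omega^n$ on $\Lambda$ is hyperbolic, and the definite forms make up its hyperbolicity cone. By \cite{Ga}, the derivative of a hyperbolic polynomial in a direction of its cone is hyperbolic with respect to every element of that cone. Applying this $n-2$ times, we see that the quadratic polynomial $t\mapsto(\zeta+t\lambda)^2\Theta$ has real roots. If its linear term vanishes, its constant term is therefore nonpositive.
\end{proof}

\subsection{The Hodge index theorem}
\label{ss:hodge}

We now apply these notions at each point of $X$. All forms are smooth. We have $\tau\partial=\db\tau$ and $\tau\db=-\partial\tau$. Hence a closed section of $\Lambda$ is killed by both $\partial$ and $\db$.

\begin{prop}
\label{prop:hodge}
Let $\lambda$ be a closed positive form on $X$, and let $\Theta$ be a product of $n-2$ closed positive forms. Then every closed section $\zeta$ of $\Lambda$ satisfies
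\[
\int_X\zeta^2\Theta\cdot\int_X\lambda^2\Theta\le\Bigl(\int_X\zeta\lambda\Theta\Bigr)^2 .
\]
\end{prop}

\begin{proof}
Adding $\varepsilon\omega$ and passing to the limit, we may assume that $\lambda$ and the factors of $\Theta$ are definite. After subtracting a multiple of $\lambda$ from $\zeta$, we must show that $\int\zeta\lambda\Theta=0$ implies $\int\zeta^2\Theta\le 0$.

For a real function $f$, the form $\ii\partial\db f$ is a section of $\Lambda$, and $\ii\,\partial f\wedge\db f=[\partial f]$. By Lemma \ref{lem:point}, the operator $f\mapsto(\ii\partial\db f)\lambda\Theta/\omega^n$ is real and elliptic. Since $\lambda\Theta$ is killed by $\partial$ and $\db$, this operator is formally self-adjoint, and its kernel consists of the constants. So there is a real function $f$ such that $\zeta'=\zeta+\ii\partial\db f$ satisfies $\zeta'\lambda\Theta=0$ everywhere. By Stokes' theorem and Lemma \ref{lem:point}\eqref{pt2}, $\int\zeta^2\Theta=\int\zeta'^2\Theta\le 0$.
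\end{proof}

From now on we fix $k$ with $2\le k\le n$. For a $2k$--form $\eta$ we write
\[
\langle\eta\rangle=\int_X\eta\,\omega^{n-k}\, .
\]

\begin{corollary}
\label{cor:rkt}
Closed positive forms $\lambda,u_1,\dots,u_k$ satisfy
\[
\langle u_1\cdots u_k\rangle\,\langle\lambda^k\rangle^{k-1}\le 2^{k(k-1)/2}\prod_{m=1}^k\langle u_m\lambda^{k-1}\rangle\, .
\]
\end{corollary}

\begin{proof}
We may again assume that all the forms are definite. For $I\subseteq\{1,\dots,k\}$, put $P(I)=\langle\lambda^{k-|I|}\prod_{i\in I}u_i\rangle>0$. Let $p\ne m$ lie outside $I$. Apply Proposition \ref{prop:hodge} to $\zeta=su_p+s^{-1}u_m$ and $\Theta=\omega^{n-k}\lambda^{k-2-|I|}\prod_{i\in I}u_i$. Since $\zeta^2\Theta\ge 2u_pu_m\Theta$, we get
\[
2P(I\cup\{p,m\})\,P(I)\le\bigl(sP(I\cup\{p\})+s^{-1}P(I\cup\{m\})\bigr)^2 .
\]
The minimum of the right side over $s>0$ is $4P(I\cup\{p\})P(I\cup\{m\})$. Thus the ratio $P(I\cup\{m\})/P(I)$ at most doubles when an element is added to $I$. It follows that
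\[
\frac{P(\{1,\dots,m\})}{P(\{1,\dots,m-1\})}\le 2^{m-1}\frac{P(\{m\})}{P(\emptyset)}\, .
\]
Multiply these inequalities for $m=1,\dots,k$.
\end{proof}

\section{Twisted harmonic forms}
\label{sec:harm}

In this section and the next two, $\rho$ is irreducible of rank $\ell$, and $(E,D)$ is the associated flat bundle.

\subsection{Harmonic bundles}
\label{ss:hb}

We recall the facts we need from Corlette \cite{Co} and Simpson \cite[\S\S 1--2]{Si1}. The bundle $E$ carries a pluriharmonic metric $h$. Write $D=\partial+\db+\theta+\theta^*$, where $\nabla=\partial+\db$ is a unitary connection, $\theta$ has type $(1,0)$, and $\theta^*$ is its adjoint. The Laplacian of $D$ is twice that of $D'=\partial+\theta^*$, and twice that of $D''=\db+\theta$. Hence the harmonic representative $\alpha$ of a class in $H^1(X,V)$ satisfies $D'\alpha=D''\alpha=0$. We identify classes with their harmonic representatives. If $\alpha'$ and $\alpha''$ are the parts of $\alpha$ of types $(1,0)$ and $(0,1)$, these equations read
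\begin{equation}
\label{eq:harm}
\begin{gathered}
\partial\alpha'=\theta\wedge\alpha'=0\, ,\qquad \db\alpha''=\theta^*\wedge\alpha''=0\, ,\\
\db\alpha'=-\theta\wedge\alpha''\, ,\qquad \partial\alpha''=-\theta^*\wedge\alpha'\, .
\end{gathered}
\end{equation}

In holomorphic coordinates and a flat frame, $h$ is a harmonic map from a Euclidean domain to a symmetric space, so it is real analytic. Differentiating the second line of \eqref{eq:harm}, we express the Euclidean Laplacians of the coefficients of $\alpha$ through a first order linear operator with analytic coefficients. Hence $\alpha$ is real analytic too.

\subsection{The pairing}
\label{ss:phi}

Let $\alpha^1,\dots,\alpha^\ell$ denote the components of $\alpha$ in an $h$--orthonormal frame. For $\alpha,\beta\in H^1(X,V)$, put
\begin{equation}
\label{eq:phi}
\Phi(\alpha,\beta)=\ii\sum_s\alpha^s\wedge\tau\beta^s=\ii\,h(\alpha,\beta'-\beta'')\, .
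\end{equation}
This is a global $2$--form, linear in $\alpha$ and antilinear in $\beta$. Directly from the definition,
\begin{equation}
\label{eq:sym}
\tau\Phi(\alpha,\beta)=-\Phi(\beta,\alpha)\, ,\qquad \Phi(\alpha,\alpha)=\sum_s[\alpha^s]\, .
\end{equation}

\begin{lemma}
\label{lem:closed}
The following hold.
\begin{enumerate}
\item \label{cl1}
The $E^*$--valued form $\beta^\dagger=h(\,\cdot\,,\beta'-\beta'')$ is closed for the dual flat connection. In particular $\Phi(\alpha,\beta)$ is closed.
\item \label{cl2}
Let $\varphi\colon Z\to X$ be a generically immersive holomorphic map from a compact connected complex manifold of dimension $m\ge 1$. If $\varphi^*\alpha$ is exact, then $\varphi^*\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric identifies the dual flat connection with $\nabla-\theta-\theta^*$. The parts of $(\nabla-\theta-\theta^*)(\beta'-\beta'')$ of types $(2,0)$, $(1,1)$ and $(0,2)$ are
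\[
\partial\beta'-\theta\wedge\beta'\, ,\qquad
(\db\beta'+\theta\wedge\beta'')-(\partial\beta''+\theta^*\wedge\beta')\, ,\qquad
\theta^*\wedge\beta''-\db\beta''\, .
\]
All three vanish by \eqref{eq:harm}, which proves \eqref{cl1}. In \eqref{cl2}, the form $\varphi^*\Phi(\alpha,\alpha)$ is exact by \eqref{cl1}, so $\int_Z\varphi^*(\Phi(\alpha,\alpha)\,\omega^{m-1})=0$. By \eqref{eq:sym} and Lemma \ref{lem:point}\eqref{pt1}, $\varphi^*\alpha$ vanishes wherever $\varphi$ is immersive, hence everywhere.
\end{proof}

\subsection{Zero sets}
\label{ss:zero}

For a subspace $K\subseteq H^1(X,V)$, let $Z(K)$ be the set of points of $X$ at which every form in $K$ vanishes. These forms need not be holomorphic. Nevertheless we have the following lemma, for which we give a direct proof; zero sets of this kind were studied by Gong and Rosay \cite{GR}.

\begin{lemma}
\label{lem:zero}
The set $Z(K)$ is a complex analytic subset of $X$.
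\end{lemma}

\begin{proof}
Choose coordinates centered at a point of $Z(K)$, and a flat frame. Let $f$ be the vector made of the coefficients of $\alpha'$ and the conjugates of the coefficients of $\alpha''$, for $\alpha$ in a basis of $K$. Then $f$ is real analytic and has zero set $Z(K)$. By the second line of \eqref{eq:harm}, $|\db f|\le C|f|$ near $0$, for some constant $C$. Let $f_0$ be the holomorphic map obtained by setting $\bar z=0$ in the Taylor series of $f$.

Let $\varphi\colon(\C,0)\to(\C^n,0)$ be a holomorphic germ. Then $f_0\circ\varphi$ is the holomorphic part of the Taylor series of $f\circ\varphi$. So if $f\circ\varphi$ vanishes identically, $f_0\circ\varphi$ does too. Otherwise let $m$ be the order of $f\circ\varphi$ at $0$. Since $\db(f\circ\varphi)=O(|s|^m)$, the leading term of $f\circ\varphi$ is holomorphic, say $as^m$ with $a\ne 0$. It is then also the leading term of $f_0\circ\varphi$, and neither map vanishes for small $s\ne 0$.

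Every real analytic arc starting at $0$ is the restriction of such a germ $\varphi$. By the curve selection lemma, $f$ and $f_0$ have the same zeros near $0$.
\end{proof}

\subsection{Stability}
\label{ss:stab}

For a subspace $W\subseteq H^1(X,V)$ and $x\in X$, let $L_x(W)$ be the $\HH$--span of the components $\alpha^s(x)$, $\alpha\in W$, inside the complexified cotangent space $T_x$. Put
\[
\nu(W)=\max_x\dim_{\HH}L_x(W)\, .
\]
By analyticity, the maximum is attained on a dense open set. Clearly $\nu(W)\ge 1$ when $W\ne 0$.

\begin{definition}
\label{def:stable}
A subspace $H\subseteq H^1(X,V)$ of dimension $b>0$ is {\em $k$--stable} if every nonzero subspace $W\subseteq H$ with $\nu(W)<k$ satisfies $\dim W<\nu(W)\,b/k$.
\end{definition}

\section{Stable subspaces}
\label{sec:stable}

Let $H$ be a $k$--stable subspace of dimension $b$. Given a basis $\alpha_1,\dots,\alpha_b$ of $H$ and a complex $b\times b$ matrix $B$, we write
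\[
\Phi(B)=\sum_{i,j}B_{ij}\,\Phi(\alpha_i,\alpha_j)\, .
\]
If $B$ is Hermitian, this is a closed section of $\Lambda$. If $B$ is positive semidefinite, then $\Phi(B)$ is positive, by \eqref{eq:sym}.

\subsection{Balanced bases}
\label{ss:bal}

Stability is used only in the next statement.

\begin{prop}
\label{prop:bal}
There is a basis of $H$ such that the form $\lambda=\sum_i\Phi(\alpha_i,\alpha_i)$ satisfies
\begin{equation}
\label{eq:bal}
\langle\Phi(B)\,\lambda^{k-1}\rangle=\frac{\tr B}{b}\qquad\text{for every matrix $B$}\, .
\end{equation}
In particular $\langle\lambda^k\rangle=1$.
\end{prop}

\begin{proof}
Start with any basis, and declare it orthonormal. We first show that the function $A\mapsto\langle\Phi(A)^k\rangle$ has a positive minimum on the set of positive definite matrices of determinant one. For such an $A$ we may write $\Phi(A)=\sum e^{t_i}\Phi(\beta_i,\beta_i)$, where $(\beta_i)$ is an orthonormal basis, $t_1\ge\dots\ge t_b$, and $\sum t_i=0$.

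For $1\le j\le k$, let $p_j$ be the least positive integer with $p_j\ge(j-1)b/k$. Let $W_j$ be the span of $\beta_1,\dots,\beta_{p_j}$, and put $u_j=\sum_{i\le p_j}\Phi(\beta_i,\beta_i)$. Stability gives $\nu(W_j)\ge j$. So, at a general point of $X$, we can choose successively $\HH$--independent covectors $\xi_1,\dots,\xi_k$, with $\xi_j$ a component of one of $\beta_1,\dots,\beta_{p_j}$. By Lemma \ref{lem:point}\eqref{pt1}, $\langle u_1\cdots u_k\rangle>0$. The orthonormal bases form a compact set, so this number has a lower bound $\delta>0$ that is independent of $A$. Each difference $\Phi(A)-e^{t_{p_j}}u_j$ is positive, and therefore
\[
\langle\Phi(A)^k\rangle\ge\delta\exp(t_{p_1}+\dots+t_{p_k})\, .
\]
For $1\le m<b$, exactly $\lfloor km/b\rfloor+1$ indices $j$ satisfy $p_j\le m$. Summation by parts gives
\[
\sum_j t_{p_j}=\sum_{m=1}^{b-1}(t_m-t_{m+1})\Bigl(\Bigl\lfloor\frac{km}{b}\Bigr\rfloor+1-\frac{km}{b}\Bigr)\ge\frac{t_1-t_b}{b}\, .
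\]
Thus our function is positive and proper, and it attains its minimum.

Change the basis so that the minimum occurs at the identity matrix. Differentiating along $A=e^{sB}$, we find that $\langle\Phi(B)\lambda^{k-1}\rangle=0$ for every traceless Hermitian $B$. Finally, rescale the basis so that $\langle\lambda^k\rangle=1$. Then \eqref{eq:bal} follows by linearity.
\end{proof}

We fix such a basis. Write $\|B\|_1$ for the trace norm of a matrix and $\|B\|_2$ for its Hilbert--Schmidt norm. Any square matrix $B$ is a combination, with coefficients $\pm 1,\pm\ii$, of four positive semidefinite matrices whose traces add up to at most $2\|B\|_1$. So Corollary \ref{cor:rkt} and \eqref{eq:bal} give
\begin{equation}
\label{eq:mixed}
\bigl|\langle\Phi(B_1)\cdots\Phi(B_k)\rangle\bigr|\le 2^{k(k-1)/2}\prod_{m=1}^k\frac{2\|B_m\|_1}{b}\, .
\end{equation}

\subsection{The trace estimate}
\label{ss:trace}

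For multi-indices $I=(i_1,\dots,i_k)$ and $J=(j_1,\dots,j_k)$ in $\{1,\dots,b\}^k$, put
\[
S_{IJ}=\langle\Phi(\alpha_{i_1},\alpha_{j_1})\cdots\Phi(\alpha_{i_k},\alpha_{j_k})\rangle\, .
\]
Applying $\tau$ to the integrand and using \eqref{eq:sym}, we see that the matrix $S$ is Hermitian. Its trace is $\langle\lambda^k\rangle=1$. Note also that
\begin{equation}
\label{eq:contract}
\sum_{I,J}S_{IJ}\,(B_1)_{i_1j_1}\cdots(B_k)_{i_kj_k}=\langle\Phi(B_1)\cdots\Phi(B_k)\rangle\, .
\end{equation}

\begin{prop}
\label{prop:trace}
We have $\tr S^2\le\gamma_k\,b^{-k}$.
\end{prop}

\begin{proof}
By definition, $\tr S^2=\langle\Omega\rangle$, where
\[
\Omega=\sum_{I,J}S_{IJ}\,\Phi(\alpha_{j_1},\alpha_{i_1})\cdots\Phi(\alpha_{j_k},\alpha_{i_k})\, .
\]
Fix a point of $X$ and unitary coordinates on its tangent space. For a $2k$--form $\eta$, the coefficient of $\eta\,\omega^{n-k}$ is $(n-k)!$ times the sum of the coefficients of the restrictions of $\eta$ to the coordinate $k$--planes. Since $\tau\Omega=(-1)^k\Omega$, the restrictions of $\Omega$ are real. As $\langle\lambda^k\rangle=1$, it suffices to prove that
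\begin{equation}
\label{eq:goal}
\Omega\le\gamma_k\,b^{-k}\lambda^k
\end{equation}
on every complex $k$--plane tangent to $X$. In the rest of the proof, pointwise expressions are restricted to one such plane, while $\langle\,\cdot\,\rangle$ keeps its global meaning. Let $\phi$ be the matrix of $2$--forms $\phi_{ij}=\Phi(\alpha_j,\alpha_i)$ on the plane, so that $\tr\phi=\lambda$.

If $\lambda$ is not definite on the plane, then all the $\alpha_i^s$ lie in a proper $\HH$--subspace, and both sides of \eqref{eq:goal} vanish. Otherwise $\lambda=[\xi_1]+\dots+[\xi_k]$ for an $\HH$--basis $(\xi_c)$. Put $\eta_{2c-1}=\xi_c$ and $\eta_{2c}=\tau\xi_c$, and let $p\mapsto p'$ be the involution exchanging $2c-1$ and $2c$. Write $\alpha_j^s=\sum_p(A_p)_{js}\,\eta_p$, with $b\times\ell$ matrices $A_p$. By \eqref{eq:phi},
\[
\phi=\ii\sum_{p<q}B_{pq}\,\eta_p\wedge\eta_q\, ,\qquad
B_{pq}=(-1)^q\,\overline{A_{q'}}\,A_p^{\mathsf T}-(-1)^p\,\overline{A_{p'}}\,A_q^{\mathsf T}\, .
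\]
Comparing the coefficients of $[\xi_c]$ in $\tr\phi=\lambda$, we get $\|A_p\|_2^2+\|A_{p'}\|_2^2=1$ for all $p$. By the Cauchy--Schwarz inequality,
\[
\|B_{pq}\|_1\le\|A_{q'}\|_2\|A_p\|_2+\|A_{p'}\|_2\|A_q\|_2\le 1\, .
\]
Now expand $\Omega$. The terms that can be nonzero are indexed by the ordered partitions of $\{1,\dots,2k\}$ into pairs $p_m<q_m$, and there are $(2k)!/2^k$ of these. By \eqref{eq:contract}, each term is
\[
\pm\langle\Phi(B_{p_1q_1})\cdots\Phi(B_{p_kq_k})\rangle\,\lambda^k/k!\, .
\]
So \eqref{eq:mixed} gives \eqref{eq:goal} with the constant $2^{k(k-1)/2}(2k)!/k!$. This settles the case $k\ge 3$.

For $k=2$ we can do better. The space $\Lambda$ of the plane has dimension $6$. With $\zeta$ as in \eqref{eq:diag}, we have $\zeta^2=c_1c_2\lambda^2$ and $\zeta\lambda=\frac12(c_1+c_2)\lambda^2$. So the wedge product is negative definite on the orthogonal complement of $\lambda$. Choose an orthogonal basis $\epsilon_0=\lambda,\epsilon_1,\dots,\epsilon_5$ of $\Lambda$ with $\epsilon_a^2=-\lambda^2$ for $a\ge 1$. The coordinates of a positive form in this basis satisfy $x_0\ge|x_a|$.

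Write $\phi=\sum_aB_a\epsilon_a$. For every $v\in\C^b$ the form $v^*\phi\,v$ is positive. Hence the matrices $B_a$ are Hermitian, and the matrices $B_0\pm B_a$ are positive semidefinite. Also $\tr B_0=1$. Adding the two inequalities $\langle\Phi(B_0\pm B_a)^2\rangle\ge 0$, and then using Proposition \ref{prop:hodge} and \eqref{eq:bal}, we obtain
\[
-\langle\Phi(B_a)^2\rangle\le\langle\Phi(B_0)^2\rangle\le\langle\Phi(B_0)\lambda\rangle^2=b^{-2}\, .
\]
By \eqref{eq:contract}, we conclude that
\[
\Omega=\Bigl(\langle\Phi(B_0)^2\rangle-\sum_{a=1}^5\langle\Phi(B_a)^2\rangle\Bigr)\lambda^2\le 6\,b^{-2}\lambda^2\, .\qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:stable}
If $H$ is $k$--stable, then the cup product $H^{\otimes k}\to H^k(X,V^{\otimes k})$ has rank at least $b^k/\gamma_k$.
\end{corollary}

\begin{proof}
Up to a constant depending only on $k$, the entry $S_{IJ}$ is obtained by pairing the $E^{\otimes k}$--valued form $\alpha_{i_1}\wedge\dots\wedge\alpha_{i_k}$ with $\alpha_{j_1}^\dagger\wedge\dots\wedge\alpha_{j_k}^\dagger\wedge\omega^{n-k}$ and integrating. The second form is closed, by Lemma \ref{lem:closed}\eqref{cl1}. So every linear relation among the cohomology classes of the first forms also holds among the rows of $S$. Hence the cup product has rank at least
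\[
\rank S\ge\frac{(\tr S)^2}{\tr S^2}\ge\frac{b^k}{\gamma_k}\, .\qedhere
\]
\end{proof}

\section{Unstable subspaces and fibrations}
\label{sec:unst}

\subsection{Compact subvarieties}
\label{ss:sub}

The next result plays the role of the Castelnuovo--de Franchis theorem for twisted harmonic forms.

\begin{prop}
\label{prop:sub}
Let $W\subseteq H^1(X,V)$ be a subspace such that $j=\nu(W)<n$ and $\dim W>2j\ell$. Then there are a subspace $W_0\subseteq W$ of codimension at most $2j\ell$, and a subset $\Sigma\subseteq X$ that is not of measure zero, with the following property. Each $x\in\Sigma$ lies on an irreducible compact subvariety $F_x$ of codimension at most $j$, having a resolution $\widehat F_x$ whose fundamental group maps into $N_{W_0}$. In particular $\sd(W_0)\le j$. If $j=1$, we may take $W_0=W$.
\end{prop}

\begin{proof}
{\em Step 1: the subvarieties.} Write $L_x=L_x(W)$, and let $K_x$ be the kernel of the evaluation map $W\to E_x\otimes L_x$. Choose a nonempty open set $U$ on which $\dim_{\HH}L_x=j$ and the evaluation map has its maximal rank $m$. Then $m\le 2j\ell$, so $K_x\ne 0$. After shrinking $U$, there are $\alpha_1,\dots,\alpha_m\in W$ that are linearly independent at each point of $U$. Every $\alpha\in W$ can then be written on $U$ as $\alpha=\sum f_i^\alpha\alpha_i$, with real analytic functions $f_i^\alpha$.

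These functions define a map $\psi\colon U\to\Hom(W,\C^m)$, and $\psi(x)=\psi(y)$ if and only if $K_x=K_y$. Shrink $U$ again, so that it is contractible and $\psi$ has constant rank and connected fibers. All the $K_y$ with $y\in U$ have the same dimension, so the fiber through $x$ is
\[
M_x=Z(K_x)\cap U\, .
\]
It is both a real submanifold and, by Lemma \ref{lem:zero}, a complex analytic set. Its tangent spaces are complex on a dense subset, hence everywhere. So $M_x$ is a complex submanifold.

Applying $D'$ and $D''$ to $\alpha=\sum f_i^\alpha\alpha_i$, we get
\[
\sum_i\partial f_i^\alpha\wedge\alpha_i=\sum_i\db f_i^\alpha\wedge\alpha_i=0\, .
\]
Project these identities from $E_x\otimes(T_x\wedge L_x)$ to $E_x\otimes(T_x/L_x)\otimes L_x$. Since the $\alpha_i(x)$ are independent, $\partial f_i^\alpha$ and $\db f_i^\alpha$ lie in $L_x$. So do their conjugates, because $L_x$ is $\tau$--stable. Thus the complexified conormal space of $M_x$ at $x$ is contained in $L_x$, and $M_x$ has complex codimension at most $j$. Let $F_x$ be the irreducible component of $Z(K_x)$ containing $M_x$, and let $\widehat F_x\to F_x$ be a resolution that is an isomorphism over the smooth locus.

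{\em Step 2: the subspace.} As $U$ is contractible, we may identify $\pi_1(X,x)$ with $G$ for all $x\in U$. The image of $\pi_1(\widehat F_x,x)$ is a finitely generated subgroup of $G$, and there are only countably many of these. So it equals a fixed subgroup $N$ for all $x$ in a set $\Sigma\subseteq U$ that is not of measure zero. Let
\[
W_0=\ker\bigl(W\to H^1(N,V)\bigr)\, .
\]
For $x\in\Sigma$, the inflation map $H^1(N,V)\to H^1(\widehat F_x,V)$ is injective. By Lemma \ref{lem:closed}\eqref{cl2}, $W_0$ therefore consists of the forms in $W$ whose pullback to $\widehat F_x$ is zero. In particular $W_0\supseteq K_x$, so $W_0$ is nonzero and has codimension at most $2j\ell$.

{\em Step 3: the inclusion $N\subseteq N_{W_0}$.} Let $0\ne\alpha\in W_0$, and let $\Psi\colon\widetilde X\to V$ be a primitive of $\alpha$ on the universal cover. It is real analytic, and it satisfies $\Psi(gy)=\rho(g)\Psi(y)+z(g)$, where $z$ is a cocycle representing $\alpha$. Let $g\in N$ and $x\in\Sigma$, and let $y$ be the point above $x$ in the lift of $U$ that corresponds to our identifications. Since $g$ is represented by a loop in $\widehat F_x$, we have $\Psi(gy)=\Psi(y)$. So the real analytic map
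\[
\rho(g)\Psi+z(g)-\Psi
\]
vanishes on a set that is not of measure zero, and hence vanishes identically. Differentiating, we see that $\rho(g)$ fixes all the values of $d\Psi$. These values span a nonzero subrepresentation of $V$, which is all of $V$. Hence $\rho(g)=1$, and then $z(g)=0$. This proves $N\subseteq N_{W_0}$.

The set $\Sigma$ contains very general points. For such a point $x$, the fiber through $x$ of the fibration attached to $N_{W_0}$ in \S\ref{ss:sd} contains $F_x$. So $\sd(W_0)\le j$.

{\em Step 4: the case $j=1$.} Since $K_x\ne 0$, analyticity shows that $M_x\ne U$. So $M_x$ has complex codimension one, and its complexified conormal space at each point $y$ equals $L_y$. Therefore every form in $W$ pulls back to zero on $M_x$, and by analyticity on $\widehat F_x$. Hence $W_0=W$.
\end{proof}

\subsection{The case of curves}
\label{ss:curves}

When $j=1$ we obtain an exact factorization.

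\begin{corollary}
\label{cor:curve}
If $\nu(W)=1$ and $\dim W>2\ell$, then $\rho$ factors through $\Gamma_f$ for a hyperbolic pencil $f$, and $W\subseteq H^1(\Gamma_f,V)$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:sub}, $\sd(W)\le 1$. The nonzero space $W$ is inflated from $G/N_W$, so this group is infinite and $\sd(W)=1$. An almost holomorphic map to a curve is holomorphic, so the fibration attached to $N_W$ is a pencil $f$. For a very general $x\in\Sigma$, the subvariety $F_x$ has codimension at most one and lies in a smooth fiber of $f$. It is therefore equal to that fiber, and $N_f\subseteq N_W$. It follows that $\rho$ factors through $\Gamma_f$ and that $W\subseteq H^1(\Gamma_f,V)$.

If $f$ were not hyperbolic, then $\Gamma_f$ would have a finite index subgroup that is trivial or isomorphic to $\Z^2$. This would force $\dim H^1(\Gamma_f,V)\le 2\ell$, a contradiction.
\end{proof}

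\section{Proofs of the main results}
\label{sec:pfs}

\subsection{Proof of Theorem \ref{thm:cup}}

If $H$ is $k$--stable, then \eqref{cp1} holds by Corollary \ref{cor:stable}. Otherwise there is a nonzero subspace $W\subseteq H$ with $j=\nu(W)<k$ and $\dim W\ge jb/k>2j\ell$. The subspace $W_0$ given by Proposition \ref{prop:sub} satisfies \eqref{cp2}. When $k=2$ we have $j=1$ and $\dim W\ge b/2$, so the last assertion follows from Corollary \ref{cor:curve}. \hfill $\square$

\subsection{Proof of Theorem \ref{thm:depth}}

Let $H$ be a complement of $H^1_{<k}(X,V)$, and let $b=\dim H$. We may assume that $b>2k\ell$. The second alternative of Theorem \ref{thm:cup} is excluded by the choice of $H$. Computing with cellular cochains, we get
\[
b^k/\gamma_k\le\dim H^k(X,V^{\otimes k})\le c_k(X)\,\ell^k\, ,
\]
so $b\le\kappa_k(X)\,\ell$. If $\sd(\rho)\ge k$, then $H^1_{<k}(X,V)=0$. The last assertion follows because $b_1$ is subadditive in short exact sequences of representations. \hfill $\square$

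\subsection{Proof of Corollary \ref{cor:covers}}

Lifting cells gives $c_k(X')\le d\,c_k(X)$. So \eqref{cv1} is Theorem \ref{thm:depth}, applied to $X'$.

In \eqref{cv2}, let $\Gamma_0\subseteq\Gamma$ be torsion-free of finite index. Restriction from $\Gamma'$ to $\Gamma'\cap\Gamma_0$ is injective on cohomology, and $[\Gamma_0:\Gamma'\cap\Gamma_0]\le[\Gamma:\Gamma']$. So we may assume that $\Gamma$ is the fundamental group of a smooth compact ball quotient $X$. By Borel's density theorem, $V$ is irreducible on every finite index subgroup of $\Gamma$. The kernel of $V$ in $\SU(n,1)$ is finite, so $\Gamma$ acts faithfully on $V$. The ball has no compact subvarieties of positive dimension, hence the Shafarevich dimension is $n$. Now apply \eqref{cv1}. \hfill $\square$

\subsection{Proof of Theorem \ref{thm:pencil}}

Put $m=\lfloor\ell\sqrt{6R}\rfloor+1$. Then $4\ell<m\le b_1(X,\rho)$. The cup product on $H^1(X,V)$ factors through $H^2(G,V\otimes V)$. This space embeds in the second cohomology of the presentation complex, so its dimension is at most $R\ell^2<m^2/6$. By Theorem \ref{thm:cup}, for each $m$--dimensional subspace $H$ of $H^1(X,V)$ there is a hyperbolic pencil $f$ such that $\rho$ factors through $\Gamma_f$ and
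\[
\dim\bigl(H\cap H^1(\Gamma_f,V)\bigr)\ge m/2\, .
\]
For a fixed $f$, this is a Zariski closed condition on $H$. It depends only on the finitely generated subgroup $N_f$, so there are countably many such conditions. The Grassmannian is irreducible, hence a single $f$ works for all $H$. Taking $H$ general, we conclude that $H^1(\Gamma_f,V)$ has codimension at most $m/2$ in $H^1(X,V)$. \hfill $\square$

\subsection{Proof of Corollary \ref{cor:nonfib}}

Let $\beta$ be the supremum of $b_1(X,\rho)/\ell$ over all representations of all ranks $\ell\ge 1$. By subadditivity, it is also the supremum over the irreducible ones. Theorem \ref{thm:pencil} gives $\beta\le\sqrt{6R}$, which is the first claim.

Let $X$ be a surface, and let $\rho$ be irreducible with $b=b_1(X,\rho)>4\ell$. The local system $V\otimes V$ has Euler characteristic $e\ell^2$. Its first Betti number is at most $\beta\ell^2$, and so is its third, by Poincar\'e duality. Theorem \ref{thm:cup} now gives
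\[
b^2/6\le\dim H^2(X,V\otimes V)\le(e+2\beta)\,\ell^2\, .
\]
Hence either $\beta\le 4$ or $\beta^2\le 6e+12\beta$. In both cases $\beta\le 12+\sqrt{6|e|}$. \hfill $\square$

\subsection{Proof of Theorem \ref{thm:sharp}}

Let $Y_1$ be a curve of genus two, and fix a surjection $\pi_1(Y_1)\to\Z^2$. Let $Y_d$ and $Z_d$ be the connected \'etale covers of $Y_1$ defined by the subgroups $d\Z\times\Z$ and $d\Z\times k\Z$. Then $Y_d$ has genus $d+1$, and $Z_d\to Y_d$ is cyclic of degree $k$. Let $t$ be the deck transformation given by $(0,1)\in\Z^2$. The automorphism
\[
\sigma(z_1,\dots,z_k)=(z_2,\dots,z_k,tz_1)
\]
of $Z_d^k$ has order $k^2$, and $\sigma^k=(t,\dots,t)$. Every element of prime order in $\langle\sigma\rangle$ lies in $\langle\sigma^k\rangle$, so $\langle\sigma\rangle$ acts freely. Put $X_d=Z_d^k/\langle\sigma\rangle$. It is an \'etale cover of $X_1$ of degree $d^k$, so $c_k(X_d)\le c_k(X_1)\,d^k$.

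The manifold $X'=Z_d^k/\langle\sigma^k\rangle$ is a cyclic cover of $X_d$ of degree $k$. It has $k$ maps $p_i\colon X'\to Y_d$ with connected fibers. They are permuted cyclically by the deck group, and together they define a finite \'etale map $X'\to Y_d^k$. Since $\pi_1(Y_d)$ maps onto a free group of rank two, it has an irreducible representation $\chi$ of rank $\ell/k$ with infinite image. The representations $p_i^*\chi$ are irreducible. They are pairwise non-isomorphic, because only $p_i^*\chi$ is nontrivial on the intersection of $\pi_1(X')$ with the $i$--th factor of $\pi_1(Y_d)^k$. By Mackey's criterion, the representation $\rho$ of $\pi_1(X_d)$ induced from $p_1^*\chi$ is irreducible of rank $\ell$.

A subvariety of $X'$ of positive dimension maps onto $Y_d$ under some $p_i$. The fundamental group of its normalization then maps onto a finite index subgroup of $\pi_1(Y_d)$, and so has infinite image under $\rho$. Hence $\sd(\rho)=k$. Finally, by Shapiro's lemma,
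\[
b_1(X_d,\rho)=b_1(X',p_1^*\chi)\ge b_1(Y_d,\chi)=2d\ell/k\, .
\]
This completes the proof. \hfill $\square$

\end{document}
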